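\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\Nat{\mathbb N}
\newcommand\Real{\mathbb R}
\newcommand\pPCF{\mathsf{pPCF}}
\newcommand\To{\Rightarrow}
\newcommand\Num[1]{\underline{#1}}
\newcommand\Succ{\mathsf{succ}}
\newcommand\If{\mathsf{if}}
\newcommand\Coin{\mathsf{coin}}
\newcommand\Fix{\mathsf{fix}}
\newcommand\Case{\mathsf{case}}
\newcommand\Guard{\mathsf{guard}}
\newcommand\Let{\mathsf{let}}
\newcommand\Sem[1]{\llbracket #1\rrbracket}
\newcommand\Norm[1]{\|#1\|}
\newcommand\Mfin[1]{\mathcal M_{\mathrm{fin}}(#1)}
\newcommand\Runs{\mathsf{Run}}
\newcommand\Wt{\mathsf p}
\newcommand\Calls{\mathsf c}
\newcommand\App[2]{\mathsf A^{#1}_{#2}}
\newcommand\Base{\mathsf e}
\newcommand\cC{\mathcal C}
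\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\Treal{\mathsf{real}}
\renewcommand\phi{\varphi}
\renewcommand\epsilon{\varepsilon}

\title{Every continuous model of probabilistic PCF\\ is fully abstract}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
  Probabilistic coherence spaces are known to be equationally fully abstract
  for probabilistic PCF. We prove that the same holds for every extensional
  cpo model in which the ground type denotes the sub-probability distributions
  on the natural numbers, and in particular for the model of all Scott
  continuous functions. We describe the common theory of these models by a
  bisimulation, and deduce that observational equivalence is decidable in the
  finitary language. We also show that full abstraction fails for measurable
  cones and for integrable cones, the extensions of probabilistic coherence
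  spaces to continuous distributions.
\end{abstract}

\section*{Introduction}

The full abstraction problem for PCF goes back to Plotkin's observation that
the model of Scott continuous functions separates programs which no context can
tell apart~\cite{Plotkin77}. The model contains the parallel-or function, and
one can write a program which converges only if its argument is a parallel-or.
This tester is observationally equivalent to a loop but has a different
denotation. The two classical remedies are to enlarge the language and to
remove functions from the model.

Both have been applied to probabilistic languages. Goubault-Larrecq obtained
inequational full abstraction for domain-theoretic models of languages which
combine probability with non-determinism, after adding statistical termination
testers and, in the demonic case, a parallel
conditional~\cite{Goubault15,Goubault19b}. For probabilistic PCF ($\pPCF$)
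itself, the model of Scott continuous functions is known to be
adequate~\cite{Rennela20}. Probabilistic coherence spaces
(PCSs)~\cite{DanosEhrhard11} keep only those functions which are power series
with non-negative coefficients. Ehrhard, Pagani and Tasson proved that this
model is equationally fully abstract for $\pPCF$~\cite{ETP14,EPT18a}. Their
theorem has been extended to call-by-push-value~\cite{EhrhardTasson19} and to
the untyped calculus~\cite{ClairambaultPaquet18,LeventisPagani19}, and it gives
intensional full abstraction for a game model~\cite{CCPW18}. Its counterpart
for continuous distributions, where PCSs are replaced with
cones~\cite{EPT18b,EhrhardGeoffroy25}, has remained open,
see~\cite[Section~4]{Crubille26}.

The proof in~\cite{EPT18a} rests on the fact that an analytic function is
determined by its values on few arguments. One might therefore expect the
theorem to be specific to models made of analytic functions. Our main result is
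that it holds without any such assumption.
\begin{quote}
  Every extensional cpo model of $\pPCF$ with the standard ground type is
  equationally fully abstract (Theorem~\ref{th:fa}).
\end{quote}
The theorem of~\cite{EPT18a} is one instance, and we do not use it in the
proof. Another instance is the model of \emph{all} Scott continuous functions,
which contains parallel-or as well as discontinuous threshold tests. As far as
equality of programs is concerned, a coin thus makes both remedies
unnecessary.

As an example, take Plotkin's tester again. It calls its argument three times,
and a random argument may behave differently at each call. Goubault-Larrecq
showed that such an argument can pass the test with probability
$8/27$~\cite{Goubault19a}, so the tester is no longer equivalent to a loop. By
our theorem, no other pair of programs can take the place of this
counter-example, at any type and even with recursion.

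The proof goes through a syntactic description of observational equivalence.
An open program makes calls to its free variables. We show that two programs
are equivalent exactly when they give the same weight to each pair made of a
result and a \emph{multiset} of calls, the arguments of the calls being compared
in the same way. This is a normal form bisimulation in the sense
of~\cite{Lassen99}. The closest earlier result is Leventis' characterization
of the observational equivalence of the untyped probabilistic
$\lambda$-calculus by B\"ohm-like trees~\cite{Leventis18}. In the typed
setting, untyped B\"ohm-out contexts are not available, and calls return values
and commute with each other. A related question in deterministic game semantics
is whether a strategy can be recovered from its positions~\cite{BC21}. We use an
analytic perturbation argument. The resulting description makes observational
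equivalence decidable for finitary $\pPCF$, whereas it is undecidable for
finitary PCF~\cite{Loader01}.

Discreteness matters here. For the language with continuous distributions
of~\cite{EPT18b}, we exhibit two equivalent programs which are separated by
measurable cones and by integrable cones (Theorem~\ref{th:cones}). This answers
negatively, for that language, the open question mentioned above.

\paragraph*{Contents.}
Section~\ref{sec:syntax} recalls the language and defines the bisimulation.
Section~\ref{sec:models} defines the class of models. In
Section~\ref{sec:adequacy} we expand the denotation of an open term as a sum
over its executions, and deduce that every model is adequate and identifies
bisimilar terms. In Section~\ref{sec:fa}, which opens with an outline of the
method, we prove that observationally equivalent terms are bisimilar and state
the main results. Section~\ref{sec:cones} contains the counter-example for
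continuous distributions.

\section{Probabilistic PCF}\label{sec:syntax}

We use the language of~\cite{EPT18a}. Its types and terms are
\begin{align*}
  \sigma,\tau &::= \iota\mid\sigma\To\tau\\
  M,N,P &::= \Num n\mid x\mid\Succ(M)\mid\If(M,N,z\cdot P)\mid\lambda x\,M
  \mid M\,N\mid\Coin(p)\mid\Fix(M)
\end{align*}
with $n\in\Nat$ and $p\in[0,1]\cap\mathbb Q$. Variables carry their types, and
there is a countably infinite set of variables of each type. Typing is as in
PCF. The term $\Coin(p)$ has type $\iota$. In $\If(M,N,z\cdot P)$, the term $M$
and the variable $z$, bound in $P$, have type $\iota$, and $N$, $P$ and the
whole term have a common type. We write $\Omega$ for $\Fix(\lambda x\,x)$ at
any type, and $\Lambda$ for the countable set of all terms of type $\iota$,
\emph{open or closed}.

Let $N$ have type $\sigma=\sigma_1\To\cdots\To\sigma_k\To\iota$. A \emph{list
for $N$} (or for $\sigma$) is a list $\vec y$ of variables of types
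$\sigma_1,\dots,\sigma_k$, so that $N\vec y\in\Lambda$. It is \emph{fresh} if
its members are distinct and do not occur in the terms under discussion.

\subsection{Reduction rules}

The deterministic redexes $R$ and their reducts $R'$ are given by
\begin{gather*}
  (\lambda x\,M)N\to M[N/x]\qquad \Fix(M)\to M\,\Fix(M)\qquad
  \Succ(\Num n)\to\Num{n+1}\\
  \If(\Num 0,N,z\cdot P)\to N\qquad
  \If(\Num{n+1},N,z\cdot P)\to P[\Num n/z]
\end{gather*}
and the evaluation contexts are
$E::=[\,]\mid E\,N\mid\Succ(E)\mid\If(E,N,z\cdot P)$.

A \emph{call} is a triple $(x,\vec N,n)$ where $x$ is a variable,
$x\vec N\in\Lambda$ and $n\in\Nat$. It records that $x$, applied to $\vec N$,
has answered $n$. The pair $(x,n)$ is the \emph{symbol} of the call. We write
$\cC$ for the countable set of calls.

A term of $\Lambda$ which is not a numeral can be written in exactly one way
in one of the following forms. We give its \emph{transitions} in each case.
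\begin{itemize}
\item $E[R]$ has a transition to $E[R']$, of weight $1$.
\item $E[\Coin(p)]$ has transitions to $E[\Num 0]$ and $E[\Num 1]$, of weights
  $p$ and $1-p$.
\item $E[x\vec N]$, with $x\vec N\in\Lambda$, has for each $n\in\Nat$ a
  transition to $E[\Num n]$, of weight $1$ and labelled by the call
  $(x,\vec N,n)$.
\end{itemize}
A \emph{run} is a finite sequence of consecutive transitions ending in a
numeral, and $\Runs(M,m)$ is the set of runs from $M$ to $\Num m$. For a run
$w$, let $\Wt(w)$ be the product of its weights and $\Calls(w)\in\Mfin\cC$ the
multiset of its labels. Here $\Mfin I$ is the set of finite multisets over $I$.

\subsection{Observational equivalence and bisimilarity}

A closed term $M\in\Lambda$ makes no calls, and its probability of reducing to
$\Num m$ is $\Pr(M\downarrow m)=\sum_{w\in\Runs(M,m)}\Wt(w)$. Two terms of the
same type are \emph{observationally equivalent}, written $M\sim M'$, if
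$\Pr(C[M]\downarrow0)=\Pr(C[M']\downarrow0)$ for every context $C$ such that
$C[M]$ and $C[M']$ are closed of type $\iota$.

Let $\cR$ be an equivalence relation on $\Lambda$. We say that two calls
$(x,\vec N,n)$ and $(x',\vec N',n')$ are $\cR$-equivalent if they have the same
symbol and $N_i\vec y\mathrel\cR N'_i\vec y$ for every $i$ and every list
$\vec y$ for $N_i$, fresh or not. For $\nu\in\Mfin{\cC/\cR}$ we set
\[
  W_\cR(M,m,\nu)=\sum_{\substack{w\in\Runs(M,m)\\ \Calls(w)/\cR=\nu}}\Wt(w)\,,
\]
where $\Calls(w)/\cR$ is obtained by replacing each call with its class. The
relation $\cR$ is a \emph{bisimulation} if $M\mathrel\cR M'$ implies
$W_\cR(M,m,\nu)=W_\cR(M',m,\nu)$ for all $m$ and $\nu$. Two terms of $\Lambda$
are \emph{bisimilar} if some bisimulation relates them.

\subsection{Basic examples}

Finite case analysis is defined by $\Case(L;\,)=\Omega$ and, with $z$ fresh,
\[
  \Case(L;P_0,\dots,P_l)=\If(L,P_0,z\cdot\Case(z;P_1,\dots,P_l))\,.
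\]
We write $\Guard_m(L,P)$ for $\Case(L;\Omega,\dots,\Omega,P)$, with $m$ copies
of $\Omega$. This term continues as $P$ if $L$ returns $m$ and diverges
otherwise. By nesting coins and conditionals, one can also choose among finitely
many terms with prescribed rational probabilities of sum at most $1$, and
diverge with the remaining probability.

For variables $x,y$ of type $\iota$, the terms
$\Guard_0(x,\Guard_0(y,\Num0))$ and $\Guard_0(y,\Guard_0(x,\Num0))$ are
bisimilar, since the order of calls is forgotten. The terms
$\Guard_0(x,\Guard_0(x,\Num0))$ and $\Guard_0(x,\Num0)$ are not, since
multiplicities are kept. For a variable $f$ of type $\iota\To\iota$ and
$F=\Fix(\lambda x\,f(fx))$, the equivalence whose only non-trivial class is
$\{\Fix(f),F,fF\}$ is a bisimulation.

\section{Continuous models}\label{sec:models}

\subsection{Definition and examples}

By a cpo we mean a poset with a least element $\bot$ and with lubs of
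increasing sequences. A map is continuous if it is monotone and preserves these
lubs. A \emph{continuous model} is a family of cpos $D_\sigma$, indexed by
types, with the following three properties.
\begin{itemize}
\item $D_\iota$ is the set of sub-probability distributions on $\Nat$, ordered
  pointwise. We write $\Base_n$ for the Dirac distribution at $n$.
\item $D_{\sigma\To\tau}$ is a set of functions from $D_\sigma$ to $D_\tau$
  (\emph{extensionality}). Application is continuous in each of its two
  arguments, and $\bot(d)=\bot$.
\item For each term $M$ of type $\sigma$ and each environment $\rho$, mapping
  all variables to elements of the corresponding cpos, there is an element
  $\Sem M\rho\in D_\sigma$, and these elements satisfy
  \begin{gather*}
    \Sem x\rho=\rho(x)\qquad\Sem{\Num n}\rho=\Base_n\qquad
    \Sem{\Coin(p)}\rho=p\Base_0+(1-p)\Base_1\\
    \Sem{MN}\rho=\Sem M\rho(\Sem N\rho)\qquad
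    \Sem{\lambda x\,M}\rho(d)=\Sem M\rho[x\mapsto d]\\
    \Sem{\Succ(M)}\rho=\sum_n(\Sem M\rho)_n\Base_{n+1}\qquad
    \Sem{\Fix(M)}\rho=\sup_k\,(\Sem M\rho)^k(\bot)
  \end{gather*}
  and, for every list of arguments $\vec d$ leading to the ground type,
  \begin{multline*}
    \Sem{\If(M,N,z\cdot P)}\rho(\vec d)=(\Sem M\rho)_0\,\Sem N\rho(\vec d)\\
    +\sum_n(\Sem M\rho)_{n+1}\,\Sem P\rho[z\mapsto\Base_n](\vec d)\,.
  \end{multline*}
\end{itemize}
By extensionality these equations determine the interpretation. The usual
inductions show that it is compositional, that it depends only on the values of
the free variables, and that $\Sem{M[N/x]}\rho=\Sem M\rho[x\mapsto\Sem N\rho]$.
We write $\Sem M=\Sem{M'}$ for equality in all environments, and we omit $\rho$
for closed terms.

The \emph{Scott model} takes for $D_{\sigma\To\tau}$ all Scott continuous
functions, ordered pointwise, as in~\cite{Rennela20}. The \emph{PCS model}
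takes for $D_\sigma$ the set of elements of the PCS which interprets $\sigma$;
the three properties are established in~\cite{EPT18a}. In the PCS model,
functions are ordered by comparing the coefficients of their power series. This
is why we do not require the order of $D_{\sigma\To\tau}$ to be pointwise.

\subsection{Basic properties}

We fix a continuous model until the end of Section~\ref{sec:adequacy}.

\begin{lemma}\label{lem:step}
  If $R$ is a deterministic redex then $\Sem{E[R]}=\Sem{E[R']}$. If $L$ and
  $E[L]$ belong to $\Lambda$ then
  $\Sem{E[L]}\rho=\sum_n(\Sem L\rho)_n\Sem{E[\Num n]}\rho$.
\end{lemma}
\begin{proof}
  The equations and the substitution property give $\Sem R=\Sem{R'}$. The
  second statement is proved by induction on $E$, allowing $E[L]$ to have any
  type and applying both sides to arguments $\vec d$. The equations for $\Succ$
  and $\If$ are linear in the term being evaluated, which gives the inductive
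  steps.
\end{proof}

For terms of the same type, we write $M\sqsubseteq N$ if
$\Sem{\lambda\vec x\,M}\leq\Sem{\lambda\vec x\,N}$ for some list $\vec x$ of
distinct variables which contains their free variables.

\begin{lemma}\label{lem:precong}
  The relation $\sqsubseteq$ does not depend on the choice of $\vec x$. It is a
  preorder preserved by all contexts. One has $M\sqsubseteq N$ if $M=\Omega$ or
  $\Sem M=\Sem N$, and $M\sqsubseteq N$ implies $\Sem M\rho\leq\Sem N\rho$.
\end{lemma}
\begin{proof}
  Let $\vec x$ witness $M\sqsubseteq N$, let $C$ be a context, let $\vec x'$
  contain the free variables of $C[M]$ and $C[N]$, and let $h$ be fresh. For
  any $\rho$, the monotone function $\Sem{\lambda h\lambda\vec x'\,C[h\vec
  x]}\rho$ maps $\Sem{\lambda\vec x\,M}$ to $\Sem{\lambda\vec x'\,C[M]}$, and
  likewise for $N$. Hence $\vec x'$ witnesses $C[M]\sqsubseteq C[N]$. The case
  $C=[\,]$ gives independence of the list, and therefore transitivity. By
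  extensionality $\Sem{\lambda\vec x\,\Omega}=\bot$. The remaining claims follow
  from compositionality and from the monotonicity of application.
\end{proof}

\section{Adequacy}\label{sec:adequacy}

We prove an approximation theorem in the style of~\cite{Wadsworth76}. The
approximants have two indices, because bisimilarity respects the nesting depth
of calls but not the number of reduction steps.

\paragraph{Bounded terms.}
A \emph{bounded term} is obtained from a term by replacing each occurrence of
$\Fix$ with some $\Fix^k$, where $k\in\Nat$. We interpret $\Fix^k(N)$ as
$N(\cdots(N\,\Omega))$ with $k$ copies of $N$. The reduction rule is
$\Fix^{k+1}(N)\to N\,\Fix^k(N)$. A term $E[\Fix^0(N)]$ of type $\iota$ is
\emph{stuck}: it has no transition. Lemma~\ref{lem:step} holds for bounded
terms, and it shows that stuck terms denote $0$.

The \emph{successors} of a bounded term of type $\iota$ are the targets of its
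transitions and, if the term is $E[x\vec N]$, the terms $N_i\vec y$ for all $i$
and all lists $\vec y$ for $N_i$.

\begin{lemma}\label{lem:wf}
  There is no infinite sequence of bounded terms in which each term is followed
  by one of its successors.
\end{lemma}
\begin{proof}
  We use Tait's method. A bounded term of type $\iota$ is \emph{good} if no
  such sequence starts from it. A bounded term of type $\sigma\To\tau$ is good
  if its applications to good terms are good. Numerals and stuck terms are good.
  Variables are good, by induction on their types: the successors of $x\vec N$
  are numerals and terms $N_i\vec y$, where the variables $\vec y$ have smaller
  types than $x$.

  Next, if $L$ and all the $E[\Num n]$ are good terms of type $\iota$, so is
  $E[L]$. This follows by well-founded induction on $L$. Indeed, when $L$ is
  not a numeral, a successor of $E[L]$ is either a successor of $L$ or a term
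  $E[L']$ where $L'$ is a successor of $L$.

  Finally we show, by induction on a bounded term $M$, that $M\theta\,\vec N$
  is good for every substitution $\theta$ of good terms and all good arguments
  $\vec N$ leading to type $\iota$. This is immediate for variables, numerals,
  coins and applications. For an abstraction, the only successor is good by the
  inductive hypothesis. For $\Succ$ and $\If$ we apply the previous paragraph,
  since the only successor of each $E[\Num n]$ is good. For $\Fix^k$ we use an
  inner induction on $k$. Taking for $\theta$ the identity gives the lemma.
\end{proof}

\paragraph{Approximants.}
For $d,l\in\Nat$ and an ordinary or bounded term $M$, we define an ordinary
term $\App dl(M)$ by induction on $l$. At higher types we set
$\App dl(N)=\lambda\vec y\,\App dl(N\vec y)$ with $\vec y$ fresh. At type
$\iota$ we set $\App dl(M)=\Omega$ if $d=0$, if $l=0$ or if $M$ is stuck.
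Otherwise,
\begin{align*}
  \App dl(\Num n)&=\Num n\\
  \App dl(E[R])&=\App d{l-1}(E[R'])\\
  \App dl(E[\Coin(p)])&=
    \Case\big(\Coin(p);\App d{l-1}(E[\Num0]),\App d{l-1}(E[\Num1])\big)\\
  \App dl(E[x\vec N])&=\Case\big(x\,\App{d-1}{l-1}(\vec N);
    \App d{l-1}(E[\Num0]),\dots,\App d{l-1}(E[\Num l])\big)\,,
\end{align*}
where operations on lists act componentwise. The construction commutes with
permutations of variables and creates no free variable, so the choice of fresh
lists does not matter.

\begin{lemma}\label{lem:approx}
  The term $\App dl(M)$ increases with $d$ and $l$ for $\sqsubseteq$. If $M$ is
  an ordinary term and $F$ is a bounded term obtained from it, then
  $\App dl(F)\sqsubseteq\App dl(M)\sqsubseteq M$.
\end{lemma}
\begin{proof}
  Each claim is proved by induction on $l$ using Lemma~\ref{lem:precong}.
  Increasing $d$ or $l$ only replaces occurrences of $\Omega$ with other terms.
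  The same holds when passing from $F$ to $M$, because these two terms have
  corresponding transitions and arguments unless $F$ is stuck. For the last
  inequality, the inductive hypothesis gives
  \[
    \App dl(E[x\vec N])\sqsubseteq\Case(x\vec N;E[\Num0],\dots,E[\Num l])\,.
  \]
  Replace the final $\Omega$ of this $\Case$ with $E[\Succ^{l+1}(z)]$, where $z$
  is the innermost variable that it binds. By Lemma~\ref{lem:step} the
  resulting term has the denotation of $E[x\vec N]$. Redexes and coins are
  handled directly by Lemma~\ref{lem:step}, and higher types by extensionality.
\end{proof}

We can thus define $\Sem M^d\rho=\sup_l\Sem{\App dl(M)}\rho$ and
$\Sem M^\infty\rho=\sup_d\Sem M^d\rho$. Let $d\in\Nat\cup\{\infty\}$. By
continuity of application, for a fresh list $\vec y$ we have
\begin{equation}\label{eq:eta}
  \Sem N^d\rho(\vec e)=\Sem{N\vec y}^d\rho[\vec y\mapsto\vec e]\,.
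\end{equation}
Moreover, for $M$ of type $\iota$, ordinary or bounded, and with
$\infty+1=\infty$,
\begin{equation}\label{eq:runs}
  (\Sem M^{d+1}\rho)_m=\sum_{w\in\Runs(M,m)}\Wt(w)
  \prod_{(x,\vec N,n)\in\Calls(w)}\rho(x)(\Sem{\vec N}^d\rho)_n\,,
\end{equation}
where the product takes multiplicities into account. To see this for finite
$d$, unfold the definition of $\App{d+1}l(M)$. This writes
$(\Sem{\App{d+1}l(M)}\rho)_m$ as a sum over $w\in\Runs(M,m)$. The contribution
of $w$ is $0$ until $l$ is large enough for the length and the answers of $w$.
From then on it is $\Wt(w)$ times the product of the numbers
$\rho(x)(\Sem{\App d{l-j}(\vec N)}\rho)_n$, one for each $j$ such that the
$j$th transition has a label $(x,\vec N,n)$. These contributions increase with
$l$, and~\eqref{eq:runs} follows by monotone convergence. A second application
of monotone convergence gives the case $d=\infty$.

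\begin{theorem}[Expansion]\label{th:expansion}
  For every term $M$ one has $\Sem M\rho=\Sem M^\infty\rho$. Hence, for
  $M\in\Lambda$,
  \[
    (\Sem M\rho)_m=\sum_{w\in\Runs(M,m)}\Wt(w)
    \prod_{(x,\vec N,n)\in\Calls(w)}\rho(x)(\Sem{\vec N}\rho)_n\,.
  \]
\end{theorem}
\begin{proof}
  By~\eqref{eq:eta} and extensionality it suffices to treat the type $\iota$.

  Consider first a bounded term $F$. We prove $\Sem F\rho=\Sem F^\infty\rho$
  for all $\rho$ by induction along successors (Lemma~\ref{lem:wf}). Numerals
  and stuck terms are clear. If $F=E[x\vec N]$, grouping the runs
  in~\eqref{eq:runs} by their first transition gives
  \[
    \Sem F^\infty\rho
    =\sum_n\rho(x)(\Sem{\vec N}^\infty\rho)_n\,\Sem{E[\Num n]}^\infty\rho\,.
  \]
  The inductive hypothesis, with~\eqref{eq:eta} and extensionality, lets us
  erase the superscripts on the right, and we obtain $\Sem F\rho$ by
  Lemma~\ref{lem:step}. The same grouping deals with redexes and coins.

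  Now let $M\in\Lambda$, and let $M_k$ be $M$ with every $\Fix$ replaced with
  $\Fix^k$. By Lemma~\ref{lem:precong}, the elements
  $Y^k_\sigma=\Sem{\lambda f\,\Fix^k(f)}$ of $D_{(\sigma\To\sigma)\To\sigma}$
  increase with $k$. Their lub is $Y_\sigma=\Sem{\lambda f\,\Fix(f)}$, since
  the two agree on every argument. Let $M^\circ$ be obtained from $M$ by
  replacing each $\Fix$ at type $\sigma$ with an application of a fresh
  variable $g_\sigma$, and let $c=\Sem{\lambda\vec g\,M^\circ}\rho$. By
  continuity and Lemma~\ref{lem:approx},
  \[
    \Sem M\rho=c(\vec Y)=\sup_kc(\vec Y^k)=\sup_k\Sem{M_k}\rho
    =\sup_k\Sem{M_k}^\infty\rho\leq\Sem M^\infty\rho\leq\Sem M\rho\,.
    \qedhere
  \]
\end{proof}

\begin{theorem}[Adequacy]\label{th:adequacy}
  If $M\in\Lambda$ is closed then $\Sem M_m=\Pr(M\downarrow m)$. For terms of
  any type, $\Sem M=\Sem{M'}$ implies $M\sim M'$.
\end{theorem}
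\begin{proof}
  The first statement is Theorem~\ref{th:expansion} for runs without calls. The
  second follows by compositionality.
\end{proof}

\begin{theorem}\label{th:sound}
  If $M,M'\in\Lambda$ are bisimilar then $\Sem M=\Sem{M'}$.
\end{theorem}
\begin{proof}
  Let $\cR$ be a bisimulation. We show by induction on $d\in\Nat$ that
  $M\mathrel\cR M'$ implies $\Sem M^d\rho=\Sem{M'}^d\rho$ for all $\rho$. For
  $d=0$ both sides are $0$. Assume the property for $d$. If $(x,\vec N,n)$ and
  $(x,\vec N',n)$ are $\cR$-equivalent, then
  $\Sem{\vec N}^d\rho=\Sem{\vec N'}^d\rho$ by~\eqref{eq:eta} and
  extensionality. So the product in~\eqref{eq:runs} depends only on
  $\Calls(w)/\cR$, and $(\Sem M^{d+1}\rho)_m$ depends on $M$ only through the
  numbers $W_\cR(M,m,\nu)$. This gives the property for $d+1$. We conclude by
  Theorem~\ref{th:expansion}.
\end{proof}

\section{Full abstraction}\label{sec:fa}

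It remains to prove that observationally equivalent terms are bisimilar.

\subsection{Intuition}

Theorem~\ref{th:expansion} presents a term as a power series whose
indeterminates are the calls. Up to known factors, the numbers $W_\cR(M,m,\nu)$
are the coefficients of this series once equivalent calls have been identified.
We could read them off if a context could choose the probabilities of
inequivalent calls independently. It cannot do so directly. For instance, the
two calls to $f$ in $f(f\,\Omega)$ are answered by the same function, and a
change in the answer to the inner call moves the argument of the outer one.
With recursion, infinitely many calls are tied together in this way.

We proceed in three steps. First we substitute for the variables testing terms
built from a family $\phi$ of polynomials. The probabilities of all the calls
then form the unique solution $u(\phi)$ of a contracting system of equations.
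Second, an identity between these probabilities which holds for all tests
extends, by analytic continuation and approximation, to all small Lipschitz
families $\phi$. Such a family need not be positive or monotone. Third, we use
this freedom to make $\phi$ constant near the arguments of finitely many calls,
which unties these calls from each other. We deduce the following property.
\begin{quote}
  If a power series in pairwise inequivalent calls vanishes at $u(\phi)$ for
  all small $\phi$, then so do its partial derivatives.
\end{quote}
Such a series must then be zero.

Random tests with polynomial semantics, combined with the identity theorem for
power series, come from~\cite{ETP14,EPT18a}. Replacing higher-order variables
with terms over first-order function symbols is an idea familiar from Statman's
work on the simply typed $\lambda$-calculus~\cite{Statman82}.

\subsection{Useful notions and constructs}

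\paragraph{Series in the calls.}
Let $K=[-\frac12,\frac12]^\cC$, a subset of the Banach space
$\ell^\infty(\cC)$. Products of intervals always carry the sup metric. Let
$\cS$ be the space of formal series $Q=\sum_{\mu\in\Mfin\cC}q_\mu X^\mu$ with
real coefficients such that $\sum_\mu|q_\mu|r^{\#\mu}<\infty$ for all
$0<r<1$, where $\#\mu$ is the cardinality of $\mu$. This space is closed under
the partial derivatives $\partial_a$ for $a\in\cC$. Each $Q\in\cS$ defines an
analytic function on the open unit ball of $\ell^\infty(\cC)$. Setting
$\kappa_b(Q)=\sum_\mu|q_\mu|\,\mu(b)\,2^{1-\#\mu}$ and estimating each monomial,
we get, for $u,u'\in K$,
\begin{equation}\label{eq:lip}
  \begin{gathered}
    |Q(u)-Q(u')|\leq\sum_{b\in\cC}\kappa_b(Q)\,|u_b-u'_b|\,,\\
    \sum_{b\in\cC}\kappa_b(Q)=\sum_\mu|q_\mu|\,\#\mu\,2^{1-\#\mu}<\infty\,.
  \end{gathered}
\end{equation}

For $M\in\Lambda$ and $m\in\Nat$ we define
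\[
  G_{M,m}=\sum_{w\in\Runs(M,m)}\Wt(w)
  \prod_{a=(x,\vec N,n)\in\Calls(w)}2^{-n-1}X_a\,.
\]
If each call is answered by $n$ with probability $2^{-n-1}$, the transitions
form a Markov chain, and distinct runs from $M$ are disjoint events. So the
coefficients of $G_{M,m}$ are non-negative with sum at most $1$. Since
$k2^{1-k}\leq1$ for all $k\in\Nat$, \eqref{eq:lip} shows that $G_{M,m}$ is a
$1$-Lipschitz map from $K$ to $[-1,1]$.

For a variable $x$ of type $\sigma_1\To\cdots\To\sigma_k\To\iota$, let $I_x$ be
the set of triples $(i,\vec y,m)$ where $1\leq i\leq k$, $\vec y$ is a list for
$\sigma_i$ and $m\in\Nat$. The arguments of a call $a=(x,\vec N,n)$ are
described by the $1$-Lipschitz map
\[
  \pi_a:K\to[-1,1]^{I_x}\,,\qquad
  \pi_a(u)_{(i,\vec y,m)}=G_{N_i\vec y,m}(u)\,.
\]

\paragraph{Families.}
A \emph{family} $\phi$ assigns to each symbol $(x,n)$ a Lipschitz function
$\phi_{x,n}:[-1,1]^{I_x}\to\Real$ which depends on finitely many coordinates,
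all but finitely many of these functions being $0$. For a call $a$ of symbol
$(x,n)$ we write $\phi_a=\phi_{x,n}$. Let $\Norm\phi_\infty$ be the largest of
the sup norms of the $\phi_{x,n}$, and let $\Norm\phi$ be the maximum of
$\Norm\phi_\infty$ and of their Lipschitz constants. A family is
\emph{polynomial} if all its components are polynomials. A \emph{test} is a
polynomial family with non-negative rational coefficients such that
$\Norm\phi<\frac12$. Evaluating at $(1,1,\dots)$ shows that the coefficients of
each component of a test have sum less than $\frac12$.

\paragraph{Testing terms.}
Given a test $\phi$, we define for each variable $x$ a closed term $T^\phi_x$
of the same type, by induction on this type. It has the form
$\lambda h_1\cdots\lambda h_k\,P$. The body $P$ chooses a number $n$ and a
monomial of $\phi_{x,n}$, with probability $2^{-n-1}$ times the coefficient of
that monomial. There are finitely many alternatives, of total probability less
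than $1$. If the chosen monomial is the product of the coordinates
$(i_1,\vec y_1,m_1),\dots,(i_r,\vec y_r,m_r)$, listed with multiplicities, then
$P$ continues as
\[
  \Guard_{m_1}\big(h_{i_1}T^\phi_{\vec y_1},\ \cdots\
  \Guard_{m_r}(h_{i_r}T^\phi_{\vec y_r},\Num n)\cdots\big)\,.
\]
The variables in the lists $\vec y_j$ have smaller types than $x$, so the
definition is well founded. In any continuous model, the environment
$\rho_\phi:x\mapsto\Sem{T^\phi_x}$ satisfies
\begin{equation}\label{eq:test}
  \rho_\phi(x)(\Sem{\vec N}\rho_\phi)_n=2^{-n-1}\,\phi_{x,n}
  \Big(\big((\Sem{N_i\vec y}\rho_\phi)_m\big)_{(i,\vec y,m)\in I_x}\Big)\,.
\end{equation}

\begin{lemma}\label{lem:fixpoint}
  For each family $\phi$ with $\Norm\phi<\frac12$, there is a unique
  $u=u(\phi)\in K$ such that $u_a=\phi_a(\pi_a(u))$ for all $a\in\cC$. For two
  such families,
  \begin{equation}\label{eq:stable}
    \Norm{u(\phi)}_\infty\leq\Norm\phi_\infty\qquad\text{and}\qquad
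    \Norm{u(\phi)-u(\psi)}_\infty\leq2\Norm{\phi-\psi}_\infty\,.
  \end{equation}
  If $\phi$ is a test then $(\Sem M\rho_\phi)_m=G_{M,m}(u(\phi))$ for all
  $M\in\Lambda$ and $m\in\Nat$, in every continuous model.
\end{lemma}
\begin{proof}
  The map $u\mapsto(\phi_a(\pi_a(u)))_a$ sends $K$ to $K$ and is
  $\frac12$-Lipschitz, so it has a unique fixed point. The first bound is
  clear. The second follows from
  $\Norm{u(\phi)-u(\psi)}_\infty\leq\Norm{\phi-\psi}_\infty
  +\frac12\Norm{u(\phi)-u(\psi)}_\infty$.

  Let $\phi$ be a test. For $a=(x,\vec N,n)$, let $u_a$ be $2^{n+1}$ times the
  quantity~\eqref{eq:test}. Then $u\in K$, and Theorem~\ref{th:expansion} gives
  $(\Sem M\rho_\phi)_m=G_{M,m}(u)$ for all $M$ and $m$. Substituting this
  in~\eqref{eq:test} yields $u_a=\phi_a(\pi_a(u))$, so $u=u(\phi)$.
\end{proof}

For $M,M'\in\Lambda$, we write $M\equiv M'$ if
$G_{M,m}(u(\phi))=G_{M',m}(u(\phi))$ for all tests $\phi$ and all $m\in\Nat$.
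This is an equivalence relation. We fix a set $\cC_0\subseteq\cC$ containing
exactly one call from each $\equiv$-class.

\subsection{Proof of Full Abstraction}

We first pass from tests to arbitrary families.

\begin{lemma}\label{lem:extend}
  Let $Q\in\cS$ and $0<t\leq\frac12$.
  \begin{enumerate}
  \item If $V$ is a finite-dimensional vector space of polynomial families,
    then $\phi\mapsto Q(u(\phi))$ is real analytic on the convex open set
    $V^\circ=\{\phi\in V\mid\Norm\phi<\frac12\}$.
  \item Every family $\phi$ with $\Norm\phi<t$ is a limit, for
    $\Norm\cdot_\infty$, of polynomial families $\psi$ with $\Norm\psi<t$.
  \item If $Q(u(\phi))=0$ for all tests $\phi$, then $Q(u(\phi))=0$ for all
    families $\phi$ with $\Norm\phi<\frac12$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (1) The map $u\mapsto(G_{M,m}(u))_{M,m}$, with values in
  $\ell^\infty(\Lambda\times\Nat)$, is a power series whose homogeneous parts
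  come from multilinear maps of norm at most $1$. It is therefore analytic on
  the open unit ball of $\ell^\infty(\cC)$. The map
  $H(\phi,u)=(\phi_a(\pi_a(u)))_a$ is obtained by composing it with a continuous
  polynomial map $V\times\ell^\infty(\Lambda\times\Nat)\to\ell^\infty(\cC)$, so
  $H$ is analytic too.

  Let $\phi_0\in V^\circ$. By~\eqref{eq:stable}, $u_0=u(\phi_0)$ is an interior
  point of $K$. Since $H(\phi_0,\cdot)$ is $\frac12$-Lipschitz on $K$, the
  derivative of $u-H(\phi,u)$ with respect to $u$ is invertible at
  $(\phi_0,u_0)$. Under these hypotheses, the analytic implicit function
  theorem in Banach spaces~\cite[\S15]{Deimling85} provides an analytic map $v$
  defined near $\phi_0$ such that $v(\phi_0)=u_0$ and
  $v(\phi)=H(\phi,v(\phi))$. Near $\phi_0$ its values lie in $K$, so
  $v(\phi)=u(\phi)$ by uniqueness. It remains to compose with $Q$.

  (2) View a non-zero component of $\phi$ as a function on a finite-dimensional
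  cube $[-1,1]^J$. Extend it to $\Real^J$ by composing with the coordinatewise
  projection onto the cube, and convolve with a narrow Gaussian density.
  Neither operation increases the sup norm or the Lipschitz constant. The
  result is an entire function, uniformly close to the given one on the cube.
  Its Taylor polynomials converge to it uniformly on the cube, together with
  their first derivatives, so they eventually have sup norm and Lipschitz
  constant less than $t$.

  (3) Suppose first that $\phi$ is polynomial. It lies in a space $V$ spanned
  by finitely many families, each consisting of one monomial in one component.
  The tests are dense in the non-empty open subset of $V^\circ$ where all
  coefficients are positive. By~(1), $Q(u(\cdot))$ vanishes on the connected
  set $V^\circ$. The general case follows from (2), \eqref{eq:lip}
  and~\eqref{eq:stable}.
\end{proof}

Let $B\subseteq\cC_0$ be finite. A family $\phi$ with $\Norm\phi<\frac12$
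\emph{separates} $B$ if $\pi_b(u(\phi))\neq\pi_{b'}(u(\phi))$ whenever $b$ and
$b'$ are distinct elements of $B$ with the same symbol.

\begin{lemma}\label{lem:generic}
  Let $B\subseteq\cC_0$ be finite and let $0<t\leq\frac12$. Among the families
  $\phi$ with $\Norm\phi<t$, those which separate $B$ are dense for
  $\Norm\cdot_\infty$.
\end{lemma}
\begin{proof}
  By Lemma~\ref{lem:extend}(2) it suffices to approximate a polynomial family
  $\phi$. Two distinct calls $b,b'\in B$ with the same symbol are not
  $\equiv$-equivalent. So there is a coordinate $j$ such that the function
  $\psi\mapsto\pi_b(u(\psi))_j-\pi_{b'}(u(\psi))_j$ is non-zero at some test.
  Let $V$ be spanned by $\phi$ and by one such test for each pair $b,b'$. By
  Lemma~\ref{lem:extend}(1), we have finitely many non-zero analytic functions
  on the connected set $V^\circ$. The points where none of them vanishes are
  dense in $V^\circ$, and they separate $B$. Those close enough to $\phi$ have
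  norm less than $t$.
\end{proof}

The next lemma is the main step. It says that inequivalent calls satisfy no
analytic relation.

\begin{lemma}[Independence]\label{lem:indep}
  Let $Q\in\cS$ involve only indeterminates $X_b$ with $b\in\cC_0$. Assume
  that, for some $0<\epsilon\leq\frac12$, one has $Q(u(\phi))=0$ for all
  families $\phi$ with $\Norm\phi<\epsilon$. Then $Q=0$.
\end{lemma}
\begin{proof}
  Let $a\in\cC_0$ and $t=\epsilon/10$. We prove that $\partial_aQ(u(\phi))=0$
  whenever $\Norm\phi<t$. This suffices: the hypothesis then passes to all
  iterated partial derivatives of $Q$, so they all vanish at $u(0)=0$, and
  every coefficient of $Q$ is $0$.

  Fix a finite set $B\subseteq\cC_0$ containing $a$, and a family $\phi$ with
  $\Norm\phi<t$ which separates $B$. Let $u=u(\phi)$. For each symbol $s$
  occurring in $B$, choose a finite set $J_s$ of coordinates which contains
  those on which $\phi_s$ depends, and which distinguishes the points
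  $\pi_b(u)$ for the calls $b\in B$ of symbol $s$. Let
  $\mathrm d_s(v,v')=\max_{j\in J_s}|v_j-v'_j|$, with value $0$ if $J_s$ is
  empty. Then $\phi_s$ is $t$-Lipschitz for $\mathrm d_s$. Let $0<r\leq1$ be so
  small that, for each $s$, these points are at mutual
  $\mathrm d_s$-distances greater than $4r$.

  \smallskip
  \emph{We flatten $\phi$ near these points.} For $b\in B$ of symbol $s$, put
  \begin{align*}
    \chi_b(v)&=\min\big(1,\max(0,\,2-\mathrm d_s(v,\pi_b(u))/r)\big)\\
    g_b(v)&=u_b+tr\,\delta_{a,b}-\phi_s(v)
  \end{align*}
  where $\delta_{a,b}$ is the Kronecker symbol. Define a family $\psi$ by
  adding to each $\phi_s$ the functions $\chi_bg_b$ for the calls $b\in B$ of
  symbol $s$.

  Since $u_b=\phi_s(\pi_b(u))$, we have $|g_b(v)|\leq3tr$ whenever
  $\chi_b(v)\neq0$. For such a $v$ and any $v'$,
  \begin{align*}
    |\chi_b(v)g_b(v)-\chi_b(v')g_b(v')|
    &\leq|\chi_b(v)-\chi_b(v')|\,|g_b(v)|+|g_b(v)-g_b(v')|\\
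    &\leq4t\,\mathrm d_s(v,v')\,.
  \end{align*}
  So $\chi_bg_b$ is $4t$-Lipschitz. For a given symbol, at most one $\chi_b$ is
  non-zero at any point. Hence the sum added to $\phi_s$ is bounded by $3tr$
  and is $8t$-Lipschitz, and
  \[
    \Norm{\psi-\phi}_\infty\leq3tr\,,\qquad\Norm\psi\leq9t<\epsilon\,.
  \]

  \emph{We compute $u'=u(\psi)$ on $B$.} By~\eqref{eq:stable} we have
  $\Norm{u'-u}_\infty\leq6tr\leq r$. Let $b\in B$. As $\pi_b$ is $1$-Lipschitz,
  $\chi_b(\pi_b(u'))=1$, and the other cut-off functions of the same symbol
  vanish at $\pi_b(u')$. Therefore
  \[
    u'_b=\psi_b(\pi_b(u'))=u_b+tr\,\delta_{a,b}\,.
  \]

  \emph{We estimate the derivative.} Let $u''\in K$ be obtained from $u$ by
  adding $tr$ to the coordinate $a$. The points $u'$ and $u''$ agree on $B$ and
  differ by at most $6tr$ in the other coordinates. By hypothesis
  $Q(u)=Q(u')=0$, so~\eqref{eq:lip} gives
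  \[
    |Q(u'')-Q(u)|=|Q(u'')-Q(u')|
    \leq6tr\sum_{b\in\cC_0\setminus B}\kappa_b(Q)\,.
  \]
  Dividing by $tr$ and letting $r$ tend to $0$, we obtain
  \begin{equation}\label{eq:tail}
    |\partial_aQ(u(\phi))|\leq6\sum_{b\in\cC_0\setminus B}\kappa_b(Q)\,.
  \end{equation}
  The left side is continuous in $\phi$ for $\Norm\cdot_\infty$,
  by~\eqref{eq:lip} and~\eqref{eq:stable}, and the right side does not depend
  on $\phi$. By Lemma~\ref{lem:generic}, \eqref{eq:tail} thus holds for
  \emph{every} family with $\Norm\phi<t$. Since $\sum_b\kappa_b(Q)$ is finite,
  the right side tends to $0$ as $B$ exhausts $\cC_0$.
\end{proof}

\paragraph{Main statements.}
We can now show that the testing terms separate any two terms which are not
bisimilar.

\begin{theorem}[Separation]\label{th:sep}
  The relation $\equiv$ is a bisimulation.
\end{theorem}
\begin{proof}
  Let $\phi$ be any family with $\Norm\phi<\frac12$. By
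  Lemma~\ref{lem:extend}(3), $L\equiv L'$ implies
  $G_{L,m}(u(\phi))=G_{L',m}(u(\phi))$ for all $m$. It follows that
  $\equiv$-equivalent calls $a$ and $b$ satisfy
  $\pi_a(u(\phi))=\pi_b(u(\phi))$. They have the same symbol, so
  $u(\phi)_a=u(\phi)_b$.

  Let $M\equiv M'$ and $m\in\Nat$. In $G_{M,m}-G_{M',m}$, replace each
  indeterminate with that of the equivalent call in $\cC_0$. We get a series
  $Q\in\cS$ which, by the previous paragraph, vanishes at $u(\phi)$ whenever
  $\Norm\phi<\frac12$. By Lemma~\ref{lem:indep}, $Q=0$. The coefficient of $Q$
  at a multiset of classes $\nu$ is
  \[
    \big(W_\equiv(M,m,\nu)-W_\equiv(M',m,\nu)\big)\prod 2^{-n-1}\,,
  \]
  where the product ranges over the answers $n$ of the members of $\nu$. Hence
  the two weights are equal.
\end{proof}

\begin{theorem}[Full Abstraction]\label{th:fa}
  Let $M$ and $M'$ be $\pPCF$ terms of the same type and let $\vec y$ be a
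  fresh list for them. The following conditions are equivalent.
  \begin{enumerate}
  \item $M\sim M'$.
  \item $M\vec y\equiv M'\vec y$.
  \item $M\vec y$ and $M'\vec y$ are bisimilar.
  \item $\Sem M=\Sem{M'}$ in every continuous model.
  \item $\Sem M=\Sem{M'}$ in some continuous model.
  \end{enumerate}
  In particular, every continuous model is equationally fully abstract.
\end{theorem}
\begin{proof}
  Assume (1), and let $\vec x$ contain the free variables of $M$ and $M'$.
  Given a test $\phi$ and $m\in\Nat$, consider the context
  \[
    C=\Guard_m\big((\lambda\vec x\,[\,])\,T^\phi_{\vec x}\,T^\phi_{\vec y},
    \ \Num0\big)\,.
  \]
  By Theorem~\ref{th:adequacy} and Lemma~\ref{lem:fixpoint}, applied for
  instance in the Scott model, we have
  $\Pr(C[M]\downarrow0)=(\Sem{M\vec y}\rho_\phi)_m=G_{M\vec y,m}(u(\phi))$, and
  likewise for $M'$. This gives (2). Theorem~\ref{th:sep} shows that (2)
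  implies (3). Theorem~\ref{th:sound} and extensionality show that (3) implies
  (4). Continuous models exist, so (4) implies (5). Finally (5) implies (1) by
  Theorem~\ref{th:adequacy}.
\end{proof}

A first consequence is that a large class of primitives adds no discriminating
power to contexts.

\begin{corollary}
  Consider an extension of $\pPCF$ with a compositional interpretation in a
  continuous model, extending that of $\pPCF$, in which each closed term of
  type $\iota$ denotes its distribution of results. Observationally equivalent
  $\pPCF$ terms remain equivalent in all contexts of the extension.
\end{corollary}
\begin{proof}
  By Theorem~\ref{th:fa} they have the same denotation in this model.
\end{proof}

In the Scott model, one can take for example constants for the parallel-or
$(v,v')\mapsto(v_0+v'_0-v_0v'_0)\Base_0+v_1v'_1\Base_1$ and for the statistical
testers which map $v$ to $\Base_0$ if $v_0>p$ and to $0$ otherwise.

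\paragraph{The finitary language.}
\emph{Finitary $\pPCF$} has only the numerals $\Num0$ and $\Num1$, no
successor, a conditional without bound variable, and constants $\Omega$ in
place of $\Fix$. It keeps all the types and the rational coins. Its contexts
are built from the same syntax.

\begin{corollary}
  Observational equivalence in finitary $\pPCF$ is decidable.
\end{corollary}
\begin{proof}
  The preceding proofs apply to this language with $\{0,1\}$ as the set of
  results and answers. The conditional plays the role of $\Case$, the constant
  $\Omega$ is treated as a stuck term $\Fix^0(\lambda x\,x)$, and the testing
  terms are finitary. So $\sim$ coincides with $\equiv$ on $\Lambda$ and is a
  bisimulation. Conversely, if $W_\sim(M,m,\nu)=W_\sim(M',m,\nu)$ for all $m$
  and $\nu$, then $\Sem M=\Sem{M'}$ by Theorem~\ref{th:expansion}, because
  $\sim$-equivalent calls contribute equal factors. Thus $M\sim M'$ holds
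  exactly when these weights agree. Moreover, by Theorem~\ref{th:fa}, the
  $\sim$-equivalence of two calls can be checked with one fresh list for each
  argument.

  Consider the tree of iterated successors of $M\in\Lambda$, keeping one fresh
  list for each argument. It is finitely branching, hence finite by
  Lemma~\ref{lem:wf}, and its height does not depend on the chosen lists. To
  compare $M$ and $M'$, we enumerate their finitely many runs and group the
  calls which occur in them into $\sim$-classes. This requires comparisons only
  between terms whose heights are smaller than the larger of the heights of $M$
  and $M'$, so it can be done recursively. We then compare finitely many
  rational weights. Terms of higher type are first applied to a fresh list.
\end{proof}

\section{Failure of full abstraction for continuous distributions}
\label{sec:cones}

We turn to the call-by-name language of~\cite{EPT18b}. It has a ground type
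$\Treal$, numerals $\Num r$ for $r\in\Real$, fix-points, a constant
$\mathsf{sample}$, ground constructs $\mathsf{ifz}(L,M,N)$ and $\Let(x,M,N)$,
and a set of measurable primitive functions, which we assume to contain
subtraction. Two terms are observationally equivalent if they produce the same
distribution of results in every closing context of ground type.

\subsection{The models}

We consider three models: measurable cones with stable maps~\cite{EPT18b}, and
integrable cones with either stable or analytic maps~\cite{EhrhardGeoffroy25}.
We need the following facts from these papers.
\begin{itemize}
\item A type $\sigma$ denotes a normed cone $C_\sigma$, in which $k\leq k'$
  means that $k'=k+k''$ for some $k''$. Terms denote elements of its unit ball
  $B_\sigma$. The cone $C_\Treal$ consists of the finite measures on $\Real$,
  normed by total mass. The cone $C_{\sigma\To\tau}$ consists of bounded
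  functions $B_\sigma\to C_\tau$ with the sup norm. Its algebraic operations,
  and its lubs of bounded increasing sequences, are computed pointwise.
\item Each $h\in C_{\sigma\To\tau}$ is continuous and \emph{absolutely
  monotonic}: with $\Delta_{k'}h(k)=h(k+k')-h(k)$, one has
  $\Delta_{k_1}\cdots\Delta_{k_n}h(k)\geq0$ whenever
  $k+k_1+\dots+k_n\in B_\sigma$.
\item Each cone comes with a class of bounded \emph{measurable paths}. In
  $C_\Treal$ they are the bounded kernels. Evaluating a measurable path of
  $C_{\sigma\To\tau}$ at a fixed argument gives a measurable path of $C_\tau$.
  In integrable cones, measurable paths have integrals against finite measures,
  computed setwise in $C_\Treal$ and pointwise in $C_{\sigma\To\tau}$.
\item Call a map $C_\sigma\to C_\tau$ \emph{admissible} if it is linear,
  continuous, of norm at most $1$, and preserves measurable paths and, in the
  integrable case, their integrals. The restriction of an admissible map to
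  $B_\sigma$ belongs to $B_{\sigma\To\tau}$.
\item Variables, abstraction, application and fix-points are interpreted as in
  Section~\ref{sec:models}. A numeral denotes a Dirac measure $\delta_r$,
  $\mathsf{sample}$ denotes the Lebesgue measure on $[0,1]$, a primitive acts
  by push-forward of the product measure, and
  \begin{align*}
    \Sem{\mathsf{ifz}(L,M,N)}\rho&=\Sem L\rho(\{0\})\,\Sem M\rho
      +\Sem L\rho(\Real\setminus\{0\})\,\Sem N\rho\\
    \Sem{\Let(x,M,N)}\rho&=\int\Sem N\rho[x\mapsto\delta_r]\ \Sem M\rho(dr)\,.
  \end{align*}
\item In the model of~\cite{EPT18b}, a closed ground term denotes its
  distribution of results (adequacy).
\end{itemize}

\subsection{The counter-example}

Let $\tau=(\Treal\To\Treal)\To\Treal$, let $s$ be a variable of type
$\tau\To\Treal$, and set
\begin{align*}
  H&=\lambda k\,\Let(z,k\,x,\Num0)\\
  M&=\lambda s\,\Let\big(x,\mathsf{sample},
     \Let(y,s\,H,\mathsf{ifz}(y-x,\Num0,\Omega))\big)\,.
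\end{align*}
The program $M$ draws a secret $x$ and converges if $s$ returns it. The
argument $s$ can read the secret inside a function $k$ that it passes to $H$,
but $H$ discards what $k$ returns. Writing $h_r(k)=k(\delta_r)(\Real)\,\delta_0$
for the denotation of $H$ at $x=\delta_r$, we have
\begin{equation}\label{eq:secret}
  \Sem M(s)=\Big(\int_0^1s(h_r)(\{r\})\,dr\Big)\,\delta_0\,.
\end{equation}

\begin{lemma}\label{lem:secret}
  The term $M$ is observationally equivalent to $\lambda s\,\Omega$.
\end{lemma}
\begin{proof}
  We work in the model of~\cite{EPT18b}, with an analogue of the extensional
  preorder studied for PCSs in~\cite{Ehrhard20}. Define a logical relation
  $\preceq$ on the unit balls as follows. At ground type it is the order on
  measures. At higher types, $f\preceq f'$ means that $k\preceq k'$ implies
  $f(k)\preceq f'(k')$. By induction on types, $0\preceq f$ for all $f$, and
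  $\preceq$ is closed under lubs of pairs of increasing sequences. The ground
  constructs are monotone in the measures and integrands that they involve.
  Hence, by induction on terms, every term maps related environments to related
  elements.

  Let $h^\top=\Sem{\lambda k\,\Num0}$. For every $r$ we have
  $h_r\preceq h^\top$, since $h_r(k)\leq\delta_0$ for all $k$ in the unit ball.
  So $s\preceq s'$ implies $s(h_r)(\{r\})\leq s'(h^\top)(\{r\})$ for all $r$.
  The finite measure $s'(h^\top)$ has at most countably many atoms, and hence
  $\Sem M(s)=0$ by~\eqref{eq:secret}. This proves $\Sem M\preceq0$, and we also
  have $0\preceq\Sem M$, where $0=\Sem{\lambda s\,\Omega}$. Given a closed
  ground context $C$, we apply $\Sem{\lambda v\,C[v]}$, with $v$ fresh, to
  these two related pairs. We get $\Sem{C[M]}=\Sem{C[\lambda s\,\Omega]}$, and
  conclude by adequacy.
\end{proof}

The models, however, contain a functional which recovers the secret. It takes
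the linear part of its argument and eliminates a double negation.

\begin{lemma}\label{lem:catch}
  In each of the three models, there is $s\in B_{\tau\To\Treal}$ such that
  $s(h_r)=\delta_r$ for all $r\in\Real$.
\end{lemma}
\begin{proof}
  For a Borel set $U$, the map $k_U:\mu\mapsto\mu(U)\,\delta_0$ is admissible,
  so $k_U\in B_{\Treal\To\Treal}$. For $h\in C_\tau$, let
  $\bar h(k)=h(k)(\Real)$ and
  \[
    s_j(h)(U)=2^j\big(\bar h(2^{-j}k_U)-\bar h(0)\big)\,.
  \]
  The first and second differences of $\bar h$ are non-negative, so this
  sequence is non-negative and non-increasing in $j$. Let $s(h)(U)$ be its
  limit. Then
  \begin{equation}\label{eq:bound}
    0\leq s(h)(U)\leq s_j(h)(U)\leq\bar h(k_U)-\bar h(0)\leq\Norm h\,.
  \end{equation}

  We check that $s(h)$ is a measure. Let $U$ and $V$ be disjoint, so that
  $k_{U\cup V}=k_U+k_V$. Let $n=2^j$, $k=k_U/n$ and $k'=k_V/n$. The $n^2$
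  numbers $\Delta_k\Delta_{k'}\bar h(ik+i'k')$, for $0\leq i,i'<n$, have sum
  $\Delta_{k_U}\Delta_{k_V}\bar h(0)\leq\Norm h$. Each of them is at least
  $\Delta_k\Delta_{k'}\bar h(0)$, since third differences are non-negative.
  Hence
  \[
    0\leq s_j(h)(U\cup V)-s_j(h)(U)-s_j(h)(V)
    =n\,\Delta_k\Delta_{k'}\bar h(0)\leq\Norm h/n\,,
  \]
  and $s(h)$ is finitely additive. If the sets $U_i$ increase to $U$, then
  $k_{U_i}$ increases to $k_U$. By~\eqref{eq:bound}, non-negativity of second
  differences and continuity of $h$,
  \[
    s(h)(U\setminus U_i)\leq\bar h(k_{U\setminus U_i})-\bar h(0)
    \leq\bar h(k_U)-\bar h(k_{U_i})\longrightarrow0\,.
  \]
  So $s(h)$ is countably additive.

  We check that $s$ is admissible. It is linear, and has norm at most $1$
  by~\eqref{eq:bound}. If $h^i$ increases to $h$ in $C_\tau$, then
  $h-h^i\in C_\tau$, and the mass of $s(h)-s(h^i)=s(h-h^i)$ is at most
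  $(h-h^i)(k_\Real)(\Real)$, which tends to $0$. So $s$ is continuous. If
  $\gamma$ is a measurable path in $C_\tau$, each function
  $r\mapsto s_j(\gamma(r))(U)$ is measurable, and so is their limit. Hence
  $s\circ\gamma$ is a bounded kernel. In the integrable case, each map
  $h\mapsto s_j(h)(U)$ commutes with integrals, as these are computed
  pointwise. So does $h\mapsto s(h)(U)$, by~\eqref{eq:bound} and dominated
  convergence.

  Finally $s_j(h_r)(U)=\delta_r(U)$ for all $j$, so $s(h_r)=\delta_r$.
\end{proof}

\begin{theorem}\label{th:cones}
  None of the three cone models is equationally fully abstract for the language
  of~\cite{EPT18b}.
\end{theorem}
\begin{proof}
  The terms $M$ and $\lambda s\,\Omega$ are equivalent by
  Lemma~\ref{lem:secret}. At the functional $s$ of Lemma~\ref{lem:catch}, their
  denotations take the values $\delta_0$ and $0$, by~\eqref{eq:secret}.
\end{proof}

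\section*{Conclusion}

All continuous models of $\pPCF$ have the same equational theory. This theory
is observational equivalence, and it is described by a bisimulation which
forgets the order of calls. The analytic argument takes place on series
generated by the syntax, which is why the functions of the model need not be
analytic. With continuous distributions, on the other hand, even the analytic
model is not fully abstract.

Theorem~\ref{th:fa} has no analogue for the observational preorder, since the
PCS model is not inequationally fully abstract~\cite{EPT18a}. We have not
treated call-by-value at higher types or recursive types, for which PCSs are
known to be fully abstract~\cite{EhrhardTasson19}. There a call can return a
function which is called later, so multisets of calls would have to be replaced
with partially ordered structures. We also leave open whether the observational
preorder of finitary $\pPCF$ is decidable, and whether cones become fully
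abstract when they are equipped with an extensional order.

\end{document}
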